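\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Cong}{\textnormal{\textsc{Cong}}}
\newcommand{\bw}{\operatorname{bw}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\DTIME}{\mathsf{DTIME}}

\title{Tight Hardness of Approximating the Bandwidth of Caterpillars}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{Bandwidth problem} asks for an ordering of the $N$ vertices of a graph in which the longest edge is as short as possible. Feige and Talwar gave an $O(\log N/\log\log N)$-approximation for caterpillars. The strongest hardness of approximation, even for general graphs, has been the $\Omega(\sqrt{\log N/\log\log N})$ bound of Dubey, Feige and Unger. We close this gap: unless $\NP\subseteq\bigcap_{\delta>0}\DTIME(2^{n^\delta})$, the bandwidth of a caterpillar is $\Omega(\log N/\log\log N)$ hard to approximate, even if the maximum degree is three. Assuming only that $\NP$ has no quasi-polynomial time algorithms, we get a hardness of $(\log N)^{1-\epsilon}$. The proof adapts the partition systems that Bhattacharya, Chalermsook, Mehlhorn and Neumann used for Robust $k$-Median, so that they keep working when the solution may shift, fold and compress the sets.
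\end{abstract}

\section{Introduction}

A classical task in sparse matrix computation is to permute the rows and columns of a symmetric matrix so that all nonzero entries lie in a narrow band around the diagonal. In the language of graphs, it reads as follows.

\begin{definition}[Bandwidth]
The input is a graph $G=(V,E)$ with $N$ vertices. The goal is to find a bijection $\psi:V\to\{1,\ldots,N\}$ that minimizes $\max_{uv\in E}|\psi(u)-\psi(v)|$. The minimum value is the \emph{bandwidth} $\bw(G)$.
\end{definition}

The problem is NP-hard~\cite{Pap76}, and polylogarithmic approximations are known for general graphs~\cite{Fei00,DV01} and for trees~\cite{Gup01}. Much of the work on its complexity concerns \emph{caterpillars}. These are the trees in which a single path, the \emph{spine}, contains every vertex of degree at least three. The rest of a caterpillar consists of pendant paths of arbitrary length.

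Monien~\cite{Mon86} showed that Bandwidth remains NP-hard on caterpillars. Haralambides et al.~\cite{HMM91} gave an $O(\log N)$-approximation for this class, and in 2005 Feige and Talwar~\cite{FT09} improved the ratio to $O(\log N/\log\log N)$. They also showed that a better algorithm would have to give up the order of the spine, which left open whether one exists. On the negative side, Blache et al.~\cite{BKW97} ruled out an approximation scheme for trees. Unger~\cite{Ung98} and Dubey, Feige and Unger~\cite{DFU11} ruled out every constant factor for caterpillars. The latter paper also proves a hardness of $\Omega(\sqrt{\log N/\log\log N})$ unless $\NP$ has quasi-polynomial time algorithms. To our knowledge, no larger factor was known for any class of graphs.

\paragraph*{Our Results}
We determine the approximability of Bandwidth on caterpillars up to a constant factor. Unless $\NP\subseteq\bigcap_{\delta>0}\DTIME(2^{n^\delta})$, the problem is $\Omega(\log N/\log\log N)$ hard to approximate, and so the algorithm of Feige and Talwar is optimal (Theorem~\ref{th:main}). This factor is the square of the previous one, and it applies to trees and general graphs as well.

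Under the weaker assumption used in~\cite{DFU11}, the same reduction gives a hardness of $(\log N)^{1-\epsilon}$ for every $\epsilon>0$. Under the first assumption, it also shows that a constant ratio $\alpha$ requires time $2^{N^{\Omega(1/\alpha)}}$. All three bounds hold for caterpillars of maximum degree three (Theorem~\ref{th:cubic}).

\paragraph*{Our Techniques}
We start from the method by which Bhattacharya et al.~\cite{BCMN14} proved the hardness of Robust $k$-Median. They rewrite that problem as one of minimizing congestion, and then use a \emph{partition system}, a variant of the gadgets for Set Cover~\cite{LY94,Fei98}. Such a system has one partition of a ground set for each color. Parts of the same partition are disjoint, while parts of different partitions intersect. Hence any number of choices that agree on a color cause congestion one, and $r$ choices that disagree cause congestion $r$. The instance has size $n^{O(r)}$, and setting $r=n^\delta$ gives a gap of the form $\log/\log\log$.

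Bandwidth is also a congestion problem: we must map the graph to the integers, without stretching any edge, so that few vertices land on any one point. Two obstacles arise when we try to use a partition system here.

First, the reduction does not control where a set lies. The solution may shift, fold and compress each piece of the graph. We therefore take the simplest system in~\cite{BCMN14}, the hypercube, and write it along the line, with the coordinates as digits in a large base. Each color then corresponds to a length scale. Pieces of the same color can be interleaved. Pieces of different colors collide wherever they run alongside each other, even if one is compressed by a factor of $r$.

Second, one such collision adds only a constant to the congestion. We assemble an $r$-fold intersection from $r$ nested copies of the system, taking one part from each. One disagreement per level is then enough, so we need no gap in the problem we reduce from. In place of Hypergraph Label Cover we use the superstring problem: each string picks an offset as its label, and the strings that share a position must agree on a letter. Five colors suffice to encode this. A level therefore multiplies the size by only $\mathrm{poly}(n,r)$, which is what makes the bound tight.

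Several ingredients have earlier sources. The congestion formulation is the bucket arrangement of~\cite{FT09,DFU11}. A long pendant path that must pass over a smaller copy of the construction is the idea behind the Cantor combs of Chung and Seymour~\cite{CS89}. Recursive gap amplification on caterpillars, with a spine that folds so that some parts fit into the holes of others, comes from~\cite{Ung98,DFU11}. Dregi and Lokshtanov~\cite{DL14} encode choices by sliding paths along a main path. Conflicts between patterns of different frequencies have been used in shop scheduling~\cite{FS02,MS11}. Our contribution is a single level of polynomial size that is hard to lay out even under compression.

\section{Preliminaries}

We write $[i]$ for $\{1,\ldots,i\}$, $p(h)$ for the $h$-th letter of a string $p$, and $|J|$ for the length of a real interval $J$. Logarithms are to base two. Our reduction starts from the following problem.

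\begin{definition}[Binary Superstring]
\label{def:superstring}
An instance consists of nonempty strings $p_1,\ldots,p_m$ over the alphabet $\{1,2\}$, of total length $n$, and an integer $\ell\in[n]$. It is a Yes-Instance iff there are a string $z\in\{1,2\}^\ell$ and offsets $o_i\in\{0,\ldots,\ell-|p_i|\}$ such that $z(o_i+h)=p_i(h)$ for all $i\in[m]$ and $h\in[|p_i|]$.
\end{definition}

The restriction $\ell\le n$ loses nothing, since the concatenation of the strings has length $n$. The next theorem is the only external result that our lower bounds need.

\begin{theorem}[{\cite{GMS80}, see also \cite[Problem SR9]{GJ79}}]
\label{th:superstring}
Binary Superstring is NP-complete.
\end{theorem}

We now write the hypercube partition system on the nonnegative integers. Besides the parts $A_c^j$, we need sparse sets $B_c^j$, which will hold the next level of the recursion.

\begin{definition}[Partition System on the Line]
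\label{def:partition}
Let $M\ge2$ be an integer and let $C=[5]$ be the set of \emph{colors}. Write each integer $x\ge0$ in base $M$ as $x=\sum_{i\ge0}x_iM^i$. For $c\in C$ and $j\in\{0,\ldots,M-1\}$, define
\[
A_c^j=\{x : x_{2c}=j\},\qquad B_c^j=\{x : x\equiv j \pmod{M^{2c+1}}\}.
\]
A \emph{$g$-block} is a set $\{ig,\ldots,(i+1)g-1\}$ for an integer $i\ge0$.
\end{definition}

\begin{lemma}
\label{lm:partition}
The following hold for all $a,b,b'\in C$ and $j,j'\in[M-1]$.
\begin{itemize}
\item (Partition) If $j\ne j'$, then $A_a^j\cap A_a^{j'}=\emptyset$ and $B_b^j\cap B_{b'}^{j'}=\emptyset$. If $a\le b$, then $A_a^j\cap B_b^{j'}=\emptyset$, whether or not $j=j'$.
\item (Intersecting) The set $A_a^j$ contains a $1/M$ fraction of every $M^{11}$-block, including a run of $M^{2a}$ consecutive integers. The set $B_b^{j'}$ meets every $M^{2b+1}$-block.
\end{itemize}
\end{lemma}

\begin{proof}
The members of $B_b^{j'}$ are the integers with $x_0=j'$ and $x_1=\cdots=x_{2b}=0$. This gives the first property, as $j\neq0$. In an $M^e$-block, the digits $x_0,\ldots,x_{e-1}$ take each combination of values once. This gives the second property; for the run, fix $x_{2a}=j$ and all higher digits.
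\end{proof}

For $a>b$, the runs of $A_a^j$ are thus at least $M$ times longer than the gaps of $B_b^{j'}$. This slack will keep the two sets intersecting after compression.

\section{Hardness of Bandwidth on Caterpillars}
\label{sec:main}

We begin by restating Bandwidth in terms of congestion. Section~\ref{sec:reduction} gives the reduction to this problem, and Section~\ref{sec:analysis} analyzes it.

\begin{definition}[Minimum Congestion Layout]
A \emph{layout} of $G=(V,E)$ is a map $f:V\to\mathbb{Z}$ with $|f(u)-f(v)|\le1$ for all $uv\in E$. Its \emph{congestion} is $\Cong(f)=\max_y|f^{-1}(y)|$. We let $\Cong(G)$ be the least congestion of a layout of $G$.
\end{definition}

\begin{lemma}
\label{lm:equivalence}
Every graph $G$ with at least one edge satisfies $\Cong(G)\le\bw(G)\le2\,\Cong(G)$.
\end{lemma}

\begin{proof}
If $\psi$ has bandwidth $b$, then $\lceil\psi/b\rceil$ is a layout of congestion at most $b$. Conversely, sort the vertices by their values under a layout $f$. The two ends of an edge, and all vertices between them, take at most two values of $f$. So there are at most $2\,\Cong(f)$ of them.
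\end{proof}

We call the integers \emph{positions}. Given a layout $f$ and a connected subgraph $S$, let $I(S)$ be the smallest real interval containing the image of $S$. Every position in $I(S)$ holds a vertex of $S$, and $|I(S)|\le\diam(S)$.

\subsection{Reduction from Binary Superstring to Minimum Congestion Layout}
\label{sec:reduction}

We are given an instance $(p_1,\ldots,p_m,\ell)$ of total length $n$ and an integer $r\ge1$. Set
\[
M=10(n+r),\qquad \lambda=M^{16},\qquad W=M^{24(r+1)}.
\]
The number $W$ is our unit of congestion. It is large enough that the entire spine will count for at most one unit.

Every caterpillar below comes with a designated spine, which runs from a vertex $s$ to a vertex $t$. Let $H$ be such a caterpillar, and let $w\ge4$ be an even integer with $\diam(H)<w/2$. We build a caterpillar $\Gamma(H,w)$ from pieces of the following kind.

\begin{definition}[Strand]
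\label{def:strand}
A strand is specified by a \emph{type} $\{a,\ldots,b\}\subseteq C$ with $a\le b$, an \emph{index} $j\in[M-1]$, and a number $L$ of \emph{cells}, which is a multiple of $M^{11}$. Start with a path $v_0,\ldots,v_{wL}$. For $0\le x<L$, cell $x$ consists of $v_{wx},\ldots,v_{wx+w-1}$, modified as follows.
\begin{itemize}
\item If $x\in A_a^j$, the cell is \emph{heavy}. We attach $W$ new leaves to each of its $w$ vertices.
\item If $x\in B_b^j$, the cell is \emph{marked}. We replace $v_{wx+w/2}$ by a copy of $H$, so that the path enters the copy at $s$ and leaves it at $t$.
\end{itemize}
The leaves and the copy count as part of the cell.
\end{definition}

By Lemma~\ref{lm:partition}, no cell is both heavy and marked. Cell $0$ is neither. Each cell has diameter at most $2w-1$, and hence
\begin{equation}
\label{eq:cells}
\text{any $g$ consecutive cells, together with the next path vertex, have diameter at most $2wg$.}
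\end{equation}
A \emph{chain} is a sequence of strands in which the last path vertex of each strand is identified with the first path vertex of the next. The graph $\Gamma(H,w)$ has four parts.

\begin{itemize}
\item The \emph{ruler} is a chain $R_1,\ldots,R_{3\ell+2}$ of strands of index $m+1$. For $e\le3\ell+1$, the strand $R_e$ has $\lambda$ cells, and its type is $\{3\}$, $\{4\}$ or $\{1,2\}$ according to whether $e\equiv1$, $2$ or $0\pmod3$. The last strand $R_{3\ell+2}$ is the \emph{wall}. It has type $\{5\}$ and $M^{21}$ cells. We denote the first vertex of $R_1$ by $\rho$.

\item For each $i\in[m]$, \emph{token} $i$ is a chain $T_{i,1},\ldots,T_{i,3|p_i|+1}$ of strands of index $i$, each with $\lambda$ cells. The type of $T_{i,e}$ is $\{3\}$, $\{4\}$ or $\{p_i(e/3)\}$ according to whether $e\equiv1$, $2$ or $0\pmod3$.

\item The \emph{connectors} are plain paths. Connectors of $wM^{17}$ edges join the end of token $i$ to the start of token $i+1$, for $i<m$, and the end of token $m$ to $\rho$. A connector of $wM^{22}$ edges leads from the end of the wall to a new vertex $t$. We let $s$ be the first vertex of token $1$.

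\item The \emph{hairs} are $3W$ pendant paths attached to $\rho$, each with $wM^{23}$ new vertices.
\end{itemize}

The result is a caterpillar whose spine is the path from $s$ to $t$. This path includes the spine of every copy of $H$. Intuitively, $R_{3h}$ is the slot for the $h$-th letter of the superstring. Colors $3$ and $4$ align the tokens with the ruler, and the hairs and the wall keep them from leaving it.

The tokens have at most $4n$ strands in total, and so does the ruler without the wall. By~\eqref{eq:cells} and $n\le M/10$, the distance from $\rho$ is at most
\begin{equation}
\label{eq:reach}
\begin{aligned}
nwM^{17}+8nw\lambda&\le wM^{18} &&\text{for every vertex of a token,}\\
8nw\lambda+2wM^{21}&\le wM^{22} &&\text{for every vertex of the ruler.}
\end{aligned}
\end{equation}
Thus every vertex is within distance $wM^{23}$ of $\rho$, and $\diam(\Gamma(H,w))\le2wM^{23}<wM^{24}/2$.

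We may therefore iterate the construction. Let $G_0$ be a single vertex $s=t$, and let
\[
G_k=\Gamma(G_{k-1},M^{24k})\qquad\text{for } k\in[r].
\]
The reduction outputs $G_r$. Its diameter is less than $W/2$, so its spine has at most $W$ vertices. Each of them carries at most $3W$ pendant paths, of at most $W$ vertices each. Hence the number $N$ of vertices of $G_r$ satisfies
\begin{equation}
\label{eq:size}
2^r\le W\le N\le4W^3=(n+r)^{O(r)},
\end{equation}
and $G_r$ can be built in time polynomial in $N$.

\subsection{Analysis}
\label{sec:analysis}

Lemma~\ref{lm:yes} bounds the congestion by $6W$ for a Yes-Instance. Lemma~\ref{lm:no} shows that it is at least $rW/3$ for a No-Instance.

\begin{lemma}[Yes-Instance]
\label{lm:yes}
If $(p_1,\ldots,p_m,\ell)$ is a Yes-Instance, then $\Cong(G_r)\le6W$.
\end{lemma}

\begin{proof}
We show by induction that $G_k$ has a layout in which $s$ and $t$ share a position, and each position holds at most $5W$ vertices outside the spine. The lemma follows because the spine of $G_r$ has at most $W$ vertices. The case $k=0$ is trivial.

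Let $G_k=\Gamma(H,w)$, and take $z$ and $o_1,\ldots,o_m$ from Definition~\ref{def:superstring}. To \emph{place a strand at $y$} means to map each path vertex $v_i$ to $y+i$ and each leaf of a heavy cell to the position of its neighbor. Each copy of $H$ gets the inductive layout, translated so that both ends of its spine are at the position of the vertex it replaced. As $\diam(H)<w/2$, the copy stays within the $w$ positions of its cell.

Place $R_e$ at $(e-1)w\lambda$, and place $T_{i,e}$ at the same position as $R_{3o_i+e}$. Map each hair to the positions $-1,-2,\ldots,-wM^{23}$ in order. The tokens and $\rho$ lie in $[0,wM^{17}]$, and the wall lies in $[0,wM^{22}]$. The connectors are therefore long enough to be laid out, with $t$ at the position of $s$.

A negative position holds at most $3W$ vertices outside the spine. Any other position that holds such a vertex lies in the range of some cell $x$ of some $R_e$. Its vertices outside the spine come from cell $x$ of $R_e$ and from cell $x$ of the token strands placed with $R_e$. These strands have distinct indices. Their types contain a common color $c$; if $3$ divides $e$, this color is $z(e/3)$. We now apply the partition property of Lemma~\ref{lm:partition}.

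Suppose one of these cells is marked. Then $x\in B_b^{j}$ for some $j$ and some $b\ge c$. No other cell is marked, as the indices are distinct. No cell is heavy, as each type has a least color $a\le c\le b$. So only one copy of $H$ contributes, and it contributes at most $5W$ vertices. If none of the cells is marked, then for each $a\in C$ at most one strand with least color $a$ has a heavy cell $x$. Again the total is at most $5W$.
\end{proof}

For the converse we study a single level. Fix a layout $f$ of $\Gamma(H,w)$ with $\Cong(f)\le rW$, translated so that $f(\rho)=0$. We will repeatedly use $r\le M/10$.

\begin{definition}[Buried Copy]
The \emph{ballast} consists of the hair vertices and the leaves of the heavy cells that were added in forming $\Gamma(H,w)$. It is disjoint from all copies of $H$. A position $y$ is \emph{covered} if at least $W$ ballast vertices are mapped to $\{y-1,y,y+1\}$. A copy of $H$ is \emph{buried} if every position in its image is covered.
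\end{definition}

Our aim is to read off a superstring from $f$ when no copy is buried.

\begin{claim}
\label{cl:strand}
Let $S$ be a strand with $L$ cells.
\begin{enumerate}
\item[(i)] We have $|I(S)|\ge wL/M^2$.
\item[(ii)] Let $g$ divide $M^{11}$, and let $J\subseteq I(S)$ be an interval with $|J|\ge5wg$. Then all cells in some $g$-block of $S$ are mapped into $J$.
\end{enumerate}
\end{claim}

\begin{proof}
The strand has $L/M$ heavy cells, and hence at least $wWL/M$ vertices. They occupy $|I(S)|+1$ positions. So $|I(S)|+1\ge wL/(rM)\ge10wL/M^2$, which gives (i).

For (ii), choose a position $y\in J$ at distance at least $2wg$ from both ends of $J$. Some vertex of $S$ is mapped to $y$. It lies in a $g$-block of cells or is the path vertex following the last such block. By~\eqref{eq:cells}, that block is mapped into $J$.
\end{proof}

\begin{claim}
\label{cl:hairs}
After replacing $f$ by $-f$ if necessary, every position in $J_0=[-wM^{22},0]$ is covered.
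\end{claim}

\begin{proof}
The open interval $(-wM^{22},wM^{22})$ holds at most $2wM^{22}\cdot rW$ vertices. So it contains the whole image of at most $2rW/M\le W$ hairs. At least $2W$ hairs leave it, and at least $W$ of them leave on the same side, say the left. Each of these has a vertex at every position from $-wM^{22}$ to $-1$.
\end{proof}

Let $\J$ be the family that consists of $J_0$ and one interval $I(S)$ for each strand $S$ of the ruler and the tokens. It has at most $8n+2\le M$ members. By Claim~\ref{cl:strand}(i), each member has length at least $wM^{14}$. We give $I(S)$ the type of $S$, and we give $J_0$ the empty type. Two members \emph{conflict} if their types are disjoint. The next claim says that the intersecting property survives in the layout $f$.

\begin{claim}
\label{cl:conflict}
If two conflicting members of $\J$ share an interval $J$ of length $5wM^{11}$, then some copy of $H$ is buried.
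\end{claim}

\begin{proof}
Since types are intervals of colors, we can name the two members as follows. One is $I(S')$, where the type of $S'$ has largest color $b$. The other is either $J_0$, or $I(S)$ for a strand $S$ whose type has least color $a>b$.

It suffices to find an interval $J'\subseteq J$ of length at least $5wM^{2b+1}$ in which every position is covered. Indeed, by Claim~\ref{cl:strand}(ii), some $M^{2b+1}$-block of $S'$ is then mapped into $J'$. By Lemma~\ref{lm:partition} this block has a marked cell, and the copy in that cell is buried.

If the other member is $J_0$, take $J'=J$. Otherwise, Claim~\ref{cl:strand}(ii) gives an $M^{11}$-block of $S$ that is mapped into $J$. By Lemma~\ref{lm:partition}, it contains $M^{2a}$ consecutive heavy cells. Let $P$ be the path through these cells, and let $J'=I(P)$. Every position in $J'$ holds a vertex of $P$, and is covered by the $W$ leaves of that vertex. The $wWM^{2a}$ leaves attached to $P$ occupy at most $|J'|+3$ positions. As $a\ge b+1$, we get
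\[
|J'|\ge\frac{wM^{2a}}{r}-3\ge10wM^{2b+1}-3\ge5wM^{2b+1}.\qedhere
\]
\end{proof}

If no copy is buried, conflicting intervals have only short overlaps. We remove these by contracting them.

\begin{claim}
\label{cl:contract}
Suppose that no copy of $H$ is buried. Then there is a continuous nondecreasing map $\varphi:\mathbb{R}\to\mathbb{R}$ such that $\varphi(J)$ has positive length for every $J\in\J$, and $\varphi(J)$ and $\varphi(J')$ share at most one point whenever $J$ and $J'$ conflict.
\end{claim}

\begin{proof}
Let $Z$ be the union of $J\cap J'$ over all conflicting pairs. By Claim~\ref{cl:conflict}, its total length is at most $M^2\cdot5wM^{11}<wM^{14}$. Let $\varphi$ be piecewise linear, with slope $0$ on $Z$ and slope $1$ elsewhere. Every member of $\J$ has length at least $wM^{14}$, so its image has positive length.

Now let $J$ and $J'$ conflict. If they are disjoint, their images share at most one point, since $\varphi$ is monotone. If they intersect, monotonicity gives $\varphi(J)\cap\varphi(J')=\varphi(J\cap J')$. This is a single point because $J\cap J'\subseteq Z$.
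\end{proof}

\begin{claim}
\label{cl:decode}
If no copy of $H$ is buried, then $(p_1,\ldots,p_m,\ell)$ is a Yes-Instance.
\end{claim}

\begin{proof}
Take $\varphi$ from Claim~\ref{cl:contract}. Put $K_0=\varphi(J_0)$, $K_e=\varphi(I(R_e))$ for $e\in[3\ell+2]$, and $U_{i,e}=\varphi(I(T_{i,e}))$. All of these are closed intervals of positive length.

\smallskip\noindent\emph{The ruler does not fold.}
We show that there are reals $y_{-1}<y_0<\cdots<y_{3\ell+2}$ with $K_e=[y_{e-1},y_e]$ for all $e$. Consecutive intervals $K_e,K_{e+1}$ intersect, because consecutive strands share a vertex and $f(\rho)\in J_0$. Any three consecutive types in the sequence
\[
\emptyset,\ \{3\},\{4\},\{1,2\},\ \ldots,\ \{3\},\{4\},\{1,2\},\ \{3\},\{5\}
\]
are pairwise disjoint. The interval $K_1$ contains the right end $\varphi(0)$ of $K_0$ and shares no other point with $K_0$, so it starts there. Suppose the statement holds up to $e\ge1$. As $K_{e+1}$ shares exactly one point with $K_e$, it either starts at $y_e$ or ends at $y_{e-1}$. In the second case it would share more than a point with $K_{e-1}$. So it starts at $y_e$.

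\smallskip\noindent\emph{The tokens do not escape.}
By~\eqref{eq:reach}, the wall is mapped into $[-wM^{22},wM^{22}]$. Its interval has length at least $wM^{19}$ by Claim~\ref{cl:strand}(i). Less than $5wM^{11}$ of this length lies in $J_0$, by Claim~\ref{cl:conflict}. So its right end exceeds $wM^{18}$. By~\eqref{eq:reach} again, the tokens are mapped into $[-wM^{18},wM^{18}]$. Hence every $U_{i,e}$ is contained in $[y_{-1},y_{3\ell+2}]$.

\smallskip\noindent\emph{Each token has an offset.}
Fix $i$. The interval of $T_{i,e}$ conflicts with $J_0$ and with all ruler intervals, except those $I(R_{e'})$ with $e'\in[3\ell+1]$ and $e'\equiv e\pmod3$. No two of these indices $e'$ are consecutive. Therefore $U_{i,e}\subseteq K_{\pi(e)}$ for one such index $\pi(e)$. Since $U_{i,e}$ and $U_{i,e+1}$ intersect, we have $|\pi(e+1)-\pi(e)|\le1$. This difference is congruent to $1$ modulo $3$, so it equals $1$. Thus $\pi(e)=3o_i+e$ for an integer $o_i$. From $\pi(1)\ge1$ and $\pi(3|p_i|+1)\le3\ell+1$ we get $0\le o_i\le\ell-|p_i|$.

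\smallskip\noindent\emph{The tokens agree.}
Let $h\in[|p_i|]$ and $e=3(o_i+h)$. The interval $U_{i,3h}\subseteq K_e$ intersects both $U_{i,3h-1}\subseteq K_{e-1}$ and $U_{i,3h+1}\subseteq K_{e+1}$. It thus contains both ends of $K_e$, and so equals $K_e$. If $o_i+h=o_{i'}+h'$ with $i\ne i'$, then $U_{i,3h}$ and $U_{i',3h'}$ are the same interval of positive length. By Claim~\ref{cl:contract} their types are not disjoint, that is, $p_i(h)=p_{i'}(h')$. We can therefore set $z(o_i+h)=p_i(h)$ for all $i$ and $h$, and choose the remaining letters of $z\in\{1,2\}^\ell$ arbitrarily.
\end{proof}

Following buried copies through the $r$ levels now gives the $r$-fold intersection.

\begin{lemma}[No-Instance]
\label{lm:no}
If $(p_1,\ldots,p_m,\ell)$ is a No-Instance, then $\Cong(G_r)\ge rW/3$.
\end{lemma}

\begin{proof}
We prove the following for $k=0,\ldots,r$. In every layout of $G_k$ with congestion at most $rW$, the image contains a position $y$ such that at least $kW$ vertices are mapped to $\{y-1,y,y+1\}$.

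This is trivial for $k=0$. For $k\ge1$, Claim~\ref{cl:decode} gives a buried copy of $G_{k-1}$. Restrict the layout to this copy. By induction, its image contains a position $y$ such that at least $(k-1)W$ vertices of the copy are mapped to $\{y-1,y,y+1\}$. As $y$ is covered, these positions also hold $W$ ballast vertices, none of which belongs to the copy. This completes the induction.

Hence a layout of $G_r$ either has congestion more than $rW$, or maps at least $rW$ vertices to three positions.
\end{proof}

It remains to choose $r$.

\begin{theorem}
\label{th:main}
The following hold for Bandwidth on $N$-vertex caterpillars.
\begin{enumerate}
\item[(a)] Unless $\NP\subseteq\bigcap_{\delta>0}\DTIME(2^{n^\delta})$, there is a constant $c>0$ such that no polynomial time algorithm has approximation ratio $c\log N/\log\log N$ for all large $N$.
\item[(b)] Under the same assumption, there is a constant $c>0$ such that, for every fixed $\alpha\ge1$, no $\alpha$-approximation runs in time $O(2^{N^{c/\alpha}})$.
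\item[(c)] Unless $\NP\subseteq\DTIME(2^{(\log n)^{O(1)}})$, no polynomial time algorithm has approximation ratio $(\log N)^{1-\epsilon}$, for any fixed $\epsilon\in(0,1)$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemmas~\ref{lm:equivalence}, \ref{lm:yes} and~\ref{lm:no}, we have $\bw(G_r)\le12W$ for a Yes-Instance and $\bw(G_r)\ge rW/3$ for a No-Instance. So an algorithm whose ratio on $G_r$ is below $r/36$ decides the instance. We may assume that $n$ is large. Each choice below then has $r\le n$, so~\eqref{eq:size} gives $2^r\le N\le n^{\kappa r}$ for an absolute constant $\kappa$.

Under the assumption of (a) and (b), Theorem~\ref{th:superstring} yields a $\delta\in(0,1)$ such that Binary Superstring cannot be decided in time $O(2^{n^\delta})$. Let $c=\delta/(100\kappa)$.

For (a), take $r=\lceil n^{\delta/2}\rceil$. Then $\log N\le\kappa r\log n$ and $\log\log N\ge\log r\ge(\delta/2)\log n$. Hence
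\[
c\,\frac{\log N}{\log\log N}\le\frac{2c\kappa r}{\delta}=\frac{r}{50}.
\]
The algorithm would decide Binary Superstring in time $N^{O(1)}=2^{O(n^{\delta/2}\log n)}$, contrary to the choice of $\delta$.

For (b), take $r=\lceil37\alpha\rceil\le38\alpha$. Then $\alpha<r/36$, the reduction takes polynomial time, and $N^{c/\alpha}\le n^{38c\kappa}\le n^{\delta/2}$. We reach the same contradiction.

For (c), take $r=\lceil(\log n)^{1/\epsilon}\rceil$. Then $\log N\le\kappa r^{1+\epsilon}$, so $(\log N)^{1-\epsilon}\le\kappa r^{1-\epsilon^2}<r/36$. The algorithm would decide Binary Superstring in time $N^{O(1)}=2^{(\log n)^{O(1)}}$.
\end{proof}

\noindent\textbf{Tightness of the result:}
Feige and Talwar~\cite{FT09} give a polynomial time algorithm that orders any $N$-vertex caterpillar $G$ with bandwidth $O(\log N/\log\log N)\cdot\bw(G)$. Under the assumption of Theorem~\ref{th:main}(a), the best ratio achievable in polynomial time on caterpillars is therefore $\Theta(\log N/\log\log N)$.

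\section{Hardness of Bandwidth on Caterpillars of Degree Three}
\label{sec:cubic}

The caterpillar $G=G_r$ has vertices of very large degree. We now remove them, changing the congestion by only a constant factor. Let $N$ be the number of vertices of $G$, and root $G$ at $s$. We obtain $G'$ in two steps.
\begin{itemize}
\item For every vertex $v\ne s$, replace the edge from the parent of $v$ to $v$ by a path $P_v$ of $2N$ edges.
\item Let $u$ be a spine vertex of $G$ with children $v_1,\ldots,v_d$ outside the spine, where $1\le d\le N$. Then $u\ne t$, so $u$ has a successor $u^+$ on the spine. For each $i\in[d]$, move the start of $P_{v_i}$ from $u$ to the $i$-th interior vertex of $P_{u^+}$.
\end{itemize}
The graph $G'$ is a caterpillar of maximum degree three. Let $V_v$ be the set of the $2N$ vertices of $P_v$ other than its start. These sets partition $V(G')\setminus\{s\}$, so $G'$ has between $N$ and $2N^2$ vertices.

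\begin{lemma}[Yes-Instance]
\label{lm:cubicyes}
We have $\Cong(G')\le11\,\Cong(G)$. In particular, $\Cong(G')\le66W$ for a Yes-Instance.
\end{lemma}

\begin{proof}
A path of $2N$ edges can be laid out between any positions $y\le y'$ with $y'-y\le2N$ so that no position is used more than twice. To do so, walk right from $y$ to $y'+\lfloor(2N-y'+y)/2\rfloor$, pause for one step if $y'-y$ is odd, and walk back to $y'$.

Let $f$ be an optimal layout of $G$. Map each original vertex $v$ to $Nf(v)$. Lay out the paths $P_v$ as above, beginning with those on the spine. This is possible because the start of $P_v$ is mapped within distance $N$ of $Nf(u)$, where $u$ is the parent of $v$, and hence within distance $2N$ of $Nf(v)$.

If $P_v$ uses a position $y$, then $|Nf(v)-y|\le2N$, which leaves at most five values for $f(v)$. Counting $s$, the position $y$ holds at most $10\,\Cong(G)+1$ vertices.
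\end{proof}

\begin{lemma}[No-Instance]
\label{lm:cubicno}
We have $\Cong(G)\le5\,\Cong(G')$. In particular, $\Cong(G')\ge rW/15$ for a No-Instance.
\end{lemma}

\begin{proof}
Let $f'$ be an optimal layout of $G'$. Neighbors in $G$ are at distance at most $3N$ in $G'$, so $f(v)=\lfloor f'(v)/(3N)\rfloor$ is a layout of $G$. Fix a position $y$. The sets $V_v$ with $v\ne s$ and $f(v)=y$ are disjoint and have $2N$ vertices each. The layout $f'$ maps all of them into one set of $7N$ consecutive positions. Hence $|f^{-1}(y)|\le1+\frac72\Cong(G')\le5\,\Cong(G')$.
\end{proof}

By Lemma~\ref{lm:equivalence}, the bandwidth of $G'$ is at most $132W$ for a Yes-Instance and at least $rW/15$ for a No-Instance. The gap is still $\Omega(r)$, and the size is still between $2^r$ and $(n+r)^{O(r)}$. The proof of Theorem~\ref{th:main} uses nothing else, so after adjusting its constants we obtain the following.

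\begin{theorem}
\label{th:cubic}
All three parts of Theorem~\ref{th:main} hold for caterpillars of maximum degree three.
\end{theorem}

\section{Conclusion and Future Work}

A partition system written along the line shows that $\Theta(\log N/\log\log N)$ is the right approximation ratio for the bandwidth of caterpillars. Folding the spine, the one option that Feige and Talwar left open, does not help a polynomial time algorithm in the worst case.

The tight bound uses an assumption stronger than $\mathsf{P}\ne\NP$, because our reduction takes polynomial time only when the gap is constant. We do not know whether this is necessary. Is there an $\alpha$-approximation for caterpillars that runs in time $2^{N^{O(1/\alpha)}}$, matching Theorem~\ref{th:main}(b)?

For trees and general graphs we prove only the lower bound. Each of our levels gains one unit of congestion at a polynomial cost in size. Can a richer class of graphs gain more per level, and so give a hardness of $\Omega(\log N)$?

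\begin{thebibliography}{99}

\bibitem{BCMN14} S.~Bhattacharya, P.~Chalermsook, K.~Mehlhorn, and A.~Neumann. New approximability results for the robust $k$-median problem. In \emph{SWAT}, 2014. arXiv:1309.4602.

\bibitem{BKW97} G.~Blache, M.~Karpinski, and J.~Wirtgen. On approximation intractability of the bandwidth problem. Technical report, University of Bonn, 1997.

\bibitem{CS89} F.~R.~K. Chung and P.~D. Seymour. Graphs with small bandwidth and cutwidth. \emph{Discrete Math.}, 75:113--119, 1989.

\bibitem{DL14} M.~S. Dregi and D.~Lokshtanov. Parameterized complexity of bandwidth on trees. In \emph{ICALP}, 2014. arXiv:1404.7810.

\bibitem{DFU11} C.~Dubey, U.~Feige, and W.~Unger. Hardness results for approximating the bandwidth. \emph{J. Comput. Syst. Sci.}, 77(1):62--90, 2011.

\bibitem{DV01} J.~Dunagan and S.~Vempala. On Euclidean embeddings and bandwidth minimization. In \emph{RANDOM-APPROX}, 2001.

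\bibitem{Fei98} U.~Feige. A threshold of $\ln n$ for approximating set cover. \emph{J. ACM}, 45(4):634--652, 1998.

\bibitem{Fei00} U.~Feige. Approximating the bandwidth via volume respecting embeddings. \emph{J. Comput. Syst. Sci.}, 60(3):510--539, 2000.

\bibitem{FS02} U.~Feige and C.~Scheideler. Improved bounds for acyclic job shop scheduling. \emph{Combinatorica}, 22(3):361--399, 2002.

\bibitem{FT09} U.~Feige and K.~Talwar. Approximating the bandwidth of caterpillars. \emph{Algorithmica}, 55(1):190--204, 2009. Preliminary version in \emph{APPROX}, 2005.

\bibitem{GMS80} J.~Gallant, D.~Maier, and J.~A. Storer. On finding minimal length superstrings. \emph{J. Comput. Syst. Sci.}, 20(1):50--58, 1980.

\bibitem{GJ79} M.~R. Garey and D.~S. Johnson. \emph{Computers and Intractability}. Freeman, 1979.

\bibitem{Gup01} A.~Gupta. Improved bandwidth approximation for trees and chordal graphs. \emph{J. Algorithms}, 40(1):24--36, 2001.

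\bibitem{HMM91} J.~Haralambides, F.~Makedon, and B.~Monien. Bandwidth minimization: an approximation algorithm for caterpillars. \emph{Math. Systems Theory}, 24:169--177, 1991.

\bibitem{LY94} C.~Lund and M.~Yannakakis. On the hardness of approximating minimization problems. \emph{J. ACM}, 41(5):960--981, 1994.

\bibitem{MS11} M.~Mastrolilli and O.~Svensson. Hardness of approximating flow and job shop scheduling problems. \emph{J. ACM}, 58(5), 2011.

\bibitem{Mon86} B.~Monien. The bandwidth minimization problem for caterpillars with hair length 3 is NP-complete. \emph{SIAM J. Algebraic Discrete Methods}, 7(4):505--512, 1986.

\bibitem{Pap76} C.~H. Papadimitriou. The NP-completeness of the bandwidth minimization problem. \emph{Computing}, 16:263--270, 1976.

\bibitem{Ung98} W.~Unger. The complexity of the approximation of the bandwidth problem. In \emph{FOCS}, pages 82--91, 1998.

\end{thebibliography}

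\end{document}
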